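\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Notational Conventions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Hom}{\mathbf{hom}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{The Descent Problem for the Local Joyal Model Structure}
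\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper determines when descent for covers implies descent in the sense of the local Joyal model structure. On a paracompact Hausdorff space, the implication holds if and only if the space has \emph{property C}, a covering property from infinite-dimensional topology. For a profinite group, it holds if and only if every Sylow subgroup is finite. The same statements are true for the Jardine model structure. They therefore say exactly when the $\infty$-topos of sheaves on such a space or group is hypercomplete.

Meadows \cite{M1} introduced the local Joyal model structure in order to apply descent theory to presheaves of quasi-categories, with local to global calculations in mind. Its weak equivalences, like Jardine's, are tested by Boolean localization, and so its fibrant objects satisfy descent for all hypercovers. In practice one can usually check descent only for covers. Dugger, Hollander and Isaksen \cite{DHI} showed that the two conditions differ in general. Lurie proved that they agree on paracompact spaces of finite covering dimension, and that they differ on the Hilbert cube \cite[Sections 6.5.4 and 7.2]{HTT}. Hoyois \cite{Hoyois} extended the positive result to CW complexes, and Clausen and Mathew \cite{CM} proved it for spectral spaces of finite Krull dimension. An example of Wieland shows that it fails for the group $\ZZ_p$ \cite[Warning 7.2.2.31]{HTT}, and \cite{CM} has a criterion for individual sheaves of spectra on groups of finite cohomological dimension. No necessary and sufficient condition on the space, or on the group, seems to have been known.

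Sections \ref{sec1} and \ref{sec2} collect the facts about descent and paracompactness that are needed later. In particular, Lemma \ref{lem:quasi} reduces descent for quasi-categories to descent for Kan complexes.

Section \ref{sec3} proves the main result, Theorem \ref{thm:main}. It shows first that on any paracompact space, hypercovers can be replaced by countable sequences of ordinary open covers. The characterization by property C follows. The topological idea comes from Uspenskij's selection theorem \cite{Usp}, which characterizes paracompact spaces with property C by the existence of continuous selections for certain set-valued maps with contractible values. Lemmas \ref{lem:key} and \ref{lem:section} are counterparts for simplicial presheaves of the steps in his argument.

Section \ref{sec4} applies the same method twice more. For locally compact or first countable paracompact spaces, Postnikov completeness is equivalent to local finite dimensionality. For compact spaces, hypercompleteness with coefficients in a ring is equivalent to a nilpotence property of cup products.

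Section \ref{sec5} treats profinite groups, and deduces which Noetherian schemes have a hypercomplete \'etale site. Its use of $K$-theory and Tate vanishing follows the treatment of $\ZZ_p$ in \cite[Section 4]{CM}. The corresponding problem for the Zariski topology in infinite dimensions is not addressed here.

\begin{definition*}
The nerve of a poset $P$ is denoted by $B(P)$, the function complex of two simplicial sets by $\Hom(K,Y)$, and the maximal Kan subcomplex of a quasi-category by $J(Y)$. Paracompact spaces are assumed to be Hausdorff.

The site $\mathscr{C}$ always consists of the open subsets of a space, or the finite continuous $G$-sets for a profinite group $G$, or the \'etale schemes of finite type over a Noetherian scheme. These sites are subcanonical, they have finite limits and enough points, and their stalks are filtered colimits. The points supply a Boolean localization. Hence the \textbf{local weak equivalences} of \cite{Jardine} are the stalkwise weak equivalences, and the \textbf{local Joyal equivalences} of \cite{M1} are the stalkwise Joyal equivalences.

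Simplicial presheaves are usually regarded as objects of the $\infty$-category of presheaves of spaces. Thus an \textbf{equivalence} is a sectionwise weak equivalence, $\Map$ is the derived mapping space, and limits are homotopy limits. Strict models are used in the proofs of Lemmas \ref{lem:quasi}, \ref{lem:sing}, \ref{lem:key} and \ref{lem:section}.
\end{definition*}

\section{Preliminaries on Descent}\label{sec1}

\begin{definition}
Call a simplicial presheaf $F$ a \textbf{sheaf} if $F(V)\to\Map(S,F)$ is an equivalence for each covering sieve $S\subseteq V$. Call $F$ a \textbf{hypersheaf} if $\Map(-,F)$ inverts all local weak equivalences. Say that $\mathscr{C}$ is \textbf{hypercomplete} if every sheaf is a hypersheaf.
\end{definition}

The following facts are in \cite{DHI} and \cite[Sections 6.2 and 6.5]{HTT}. The hypersheaves are the presheaves which are equivalent to fibrant objects of the Jardine model structure. They are also the presheaves which satisfy descent for hypercovers. The sheaves form an $\infty$-topos. The sheafification functor $a$ preserves finite limits, and $F\to aF$ is a local weak equivalence. A site is hypercomplete if and only if every local weak equivalence of sheaves is an equivalence. A sheaf whose spaces of sections are all $n$-truncated, for a fixed $n$, is a hypersheaf.

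\begin{lemma}\label{lem:reduce}
Let $\cB$ be a set of objects of $\mathscr{C}$ such that equivalences of sheaves are detected by sections over the members of $\cB$. Let $\mathcal{K}$ be a class of sheaves which contains the hypersheaves and is closed under finite limits. Suppose that each local weak equivalence $Y\to V$ with $Y\in\mathcal{K}$ and $V\in\cB$ has a section. Then every member of $\mathcal{K}$ is a hypersheaf.
\end{lemma}

\begin{proof}
Let $F\in\mathcal{K}$, and choose a local weak equivalence $F\to Z$ to a hypersheaf. Stalks commute with finite limits, so each map
$$
F\to P_n=F^{\partial\Delta^n}\times_{Z^{\partial\Delta^n}}Z \qquad (n\geq 0)
$$
is a local weak equivalence between members of $\mathcal{K}$. The same is true of its pullback along any map $V\to P_n$ with $V\in\cB$, since $V$ is a hypersheaf. That pullback has a section. Thus $F(V)\to P_n(V)$ is surjective on path components for all $n$, which means that $F(V)\to Z(V)$ is a weak equivalence.
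\end{proof}

\begin{definition}
Let $X$ be a presheaf of quasi-categories. Say that $X$ satisfies \textbf{\v{C}ech descent} if $X(V)\to\holim_{W\in S}X(W)$ is a Joyal equivalence for each covering sieve $S\subseteq V$. Say that $X$ satisfies \textbf{quasi-injective descent} if its fibrant replacement $X\to Z$ in the local Joyal model structure \cite[Theorem 3.3]{M1} is a sectionwise Joyal equivalence.
\end{definition}

The functors $J\Hom(\Delta^n,-)$ for $n=0,1$ preserve homotopy limits of quasi-categories and together detect Joyal equivalences. Hence $X$ satisfies \v{C}ech descent if and only if the two presheaves $J\Hom(\Delta^n,X)$ are sheaves. The next lemma is the analogous statement for quasi-injective descent (compare \cite{M2}).

\begin{lemma}\label{lem:quasi}
A presheaf of quasi-categories $X$ satisfies quasi-injective descent if and only if $J\Hom(\Delta^n,X)$ is a hypersheaf for $n=0,1$. Consequently, \v{C}ech descent implies quasi-injective descent on $\mathscr{C}$ if and only if $\mathscr{C}$ is hypercomplete.
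\end{lemma}

\begin{proof}
Joyal and Tierney \cite[Section 1]{JT} construct a left Quillen functor $k_!$ from the standard model structure on simplicial sets to the Joyal model structure. Its right adjoint $k^!$ has a natural trivial fibration $k^!Y\to J(Y)$ for quasi-categories $Y$. The functor $A\mapsto k_!A\times\Delta^n$ commutes with stalks. It therefore takes trivial cofibrations of the Jardine model structure to trivial cofibrations of the local Joyal model structure.

Let $X\to Z$ be a fibrant replacement. By adjunction $k^!\Hom(\Delta^n,Z)$ is fibrant in the Jardine model structure, so $J\Hom(\Delta^n,Z)$ is a hypersheaf. The map
$$
J\Hom(\Delta^n,X)\to J\Hom(\Delta^n,Z)
$$
is a stalkwise weak equivalence, since $J\Hom(\Delta^n,-)$ commutes with filtered colimits of quasi-categories. So this map is an equivalence if and only if its source is a hypersheaf. This proves the first statement. The second follows, because $J\Hom(\Delta^n,X)\simeq X$ when $X$ is a presheaf of Kan complexes.
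\end{proof}

\section{Preliminaries on Paracompact Spaces}\label{sec2}

\begin{definition}\label{def:C}
Let $\bU=(\cU_0,\cU_1,\dots)$ be a finite or infinite sequence of open covers $\cU_n=\{U_{n,i}\}_{i\in I_n}$ of a space $T$. A \textbf{disjoint refinement} of $\bU$ consists of open sets $V_{n,i}\subseteq U_{n,i}$ such that
\begin{enumerate}
\item $V_{n,i}\cap V_{n,j}=\emptyset$ whenever $i\neq j$, and
\item the union of the $V_{n,i}$, over all $n$ and $i$, is $T$.
\end{enumerate}
The space $T$ has \textbf{property C} if every infinite sequence of open covers has a disjoint refinement.
\end{definition}

This property is due to Haver \cite{Haver} for metric spaces, and to Addis and Gresham \cite{AG} in general. See also \cite[Chapter 6]{Eng}.

A \textbf{cozero set} of $T$ is a set $\{f>0\}$, where $f:T\to[0,1]$ is continuous. If $T$ is paracompact, its cozero sets are paracompact, and they form a basis which is closed under finite intersections. By descent for covers by cozero sets, they detect equivalences of sheaves.

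\begin{lemma}\label{lem:cozero}
If $T$ has property C, then so does each cozero set $V$ of $T$.
\end{lemma}

\begin{proof}
Write $V$ as a union of closed subsets $Z_0,Z_1,\dots$ of $T$, and partition $\mathbb{N}$ into infinite sets $N_0,N_1,\dots$. Let $\bU$ be an infinite sequence of open covers of $V$. For each $k$, choose a disjoint refinement of the covers $\cU_n\cup\{T-Z_k\}$ of $T$, where $n\in N_k$. Discard the sets indexed by $T-Z_k$. Those that remain cover $Z_k$. Taken together, they form a disjoint refinement of $\bU$.
\end{proof}

The next lemma is known; see \cite[Section 7.1.3]{HTT}. A proof is included in the form that is needed.

\begin{lemma}\label{lem:sing}
Let $V$ be paracompact and let $E\to V$ be continuous. Let $M$ be the presheaf of Kan complexes on $V$ whose $k$-simplices over $W$ are the maps $W\times|\Delta^k|\to E$ over $V$. If $aM(V)$ is nonempty, then $E\to V$ has a continuous section.
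\end{lemma}

\begin{proof}
Let $\cB$ be the poset of cozero sets of $V$. Suppose that $W\in\cB$, and that $S$ is a sieve on $W$ in $\cB$ whose members $W_\alpha$ cover $W$. Order the indices totally. The presheaf $W'\mapsto B\{\alpha: W'\subseteq W_\alpha\}$ on $\cB$ is a projective cofibrant model of $S$. It has a cell $W_\sigma\times\Delta^\sigma$ for each finite nonempty set $\sigma$ of indices, where $W_\sigma=\bigcap_{\alpha\in\sigma}W_\alpha$. Glue the spaces $W_\sigma\times|\Delta^\sigma|$ in the same pattern to form a space $\widetilde W$. Then $\Map(S,M|_\cB)$ is the complex of maps $\widetilde W\to E$ over $V$. A partition of unity gives a section of $\widetilde W\to W$, and linear homotopies in the fibres show that this map is a homotopy equivalence over $W$ \cite[Proposition 4.1]{Segal}. Hence
\begin{equation}\label{eq:sing}
M(W)\simeq\Map(S,M|_\cB).
\end{equation}

Let $M'$ be the homotopy right Kan extension of $M|_\cB$ to all open sets. If $S\subseteq W$ is any covering sieve of an open set, then $S|_\cB\to W|_\cB$ is the colimit of its pullbacks to the cozero sets contained in $W$. These pullbacks are sieves of the kind just considered, so $M'$ is a sheaf by (\ref{eq:sing}). The map $M\to M'$ therefore factors through $aM$. It is an equivalence on sections over $V$, because $V\in\cB$. Thus $M(V)$ is nonempty.
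\end{proof}

\section{Descent on Paracompact Spaces}\label{sec3}

\begin{definition}\label{def:join}
Let $\bU$ be a finite or infinite sequence of open covers of an open set $V\subseteq T$. Let $I$ be the poset of pairs $(n,i)$ with $i\in I_n$, where $(m,j)<(n,i)$ if and only if $m<n$. The \textbf{join} of $\bU$ is the simplicial presheaf
$$
N(\bU)(W)=B\{(n,i)\in I: W\subseteq U_{n,i}\}.
$$
A \textbf{chain} is a finite nonempty totally ordered subset $s\subseteq I$. Write $U_s$ for the intersection of the $U_{n,i}$ with $(n,i)\in s$.
\end{definition}

The stalk of $N(\bU)$ at $x\in V$ is the join of the nonempty discrete sets $\{i\in I_n:x\in U_{n,i}\}$. It is $(n-1)$-connected if $\bU$ has $n+1$ terms, and it is contractible if $\bU$ is infinite. In the second case $N(\bU)\to V$ is a local weak equivalence. Barycentric subdivision shows that $N(\bU)$ is the homotopy colimit of the representable presheaves $U_s$, indexed by the chains.

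\begin{definition}
A presheaf $X$ of spaces, or of quasi-categories, satisfies \textbf{join descent} if
$$
X(V)\to\holim_s X(U_s)
$$
is a weak equivalence, respectively a Joyal equivalence, for every open set $V$ and every infinite sequence $\bU$ of open covers of $V$.
\end{definition}

For presheaves of spaces, this says that $\Map(-,X)$ inverts the maps $N(\bU)\to V$. So every hypersheaf satisfies join descent. If all the $\cU_n$ are equal, then $N(\bU)$ is equivalent to the sieve generated by $\cU_0$. So every presheaf which satisfies join descent is a sheaf.

The main result can now be stated. It is proved after two lemmas.

\begin{theorem}\label{thm:main}
Let $T$ be a paracompact space.
\begin{enumerate}
\item A simplicial presheaf on $T$ is a hypersheaf if and only if it satisfies join descent. A presheaf of quasi-categories on $T$ satisfies quasi-injective descent if and only if it satisfies join descent.
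\item The following are equivalent:
\begin{enumerate}
\item \v{C}ech descent implies quasi-injective descent on $T$;
\item $T$ is hypercomplete;
\item $T$ has property C.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:key}
Let $V$ be paracompact, and let $Y$ be a sheaf on $V$ with contractible stalks. Then there is an infinite sequence $\bU$ of open covers of $V$ and a map $N(\bU)\to Y$.
\end{lemma}

\begin{proof}
Represent $Y$ by a presheaf of Kan complexes. Since $Y(\emptyset)$ is contractible, it can be replaced by a point. The nondegenerate simplices of $N(\bU)(W)$ are the chains $s$ with $W\subseteq U_s$. A strict map $N(\bU)\to Y$ is therefore a family of simplices $y_s$ of $Y(U_s)$, of dimension $|s|-1$, such that $d_jy_s$ is the restriction of $y_{d_js}$.

Write $K_s$ for the intersection of the closures $\overline{U_{n,i}}$ with $(n,i)\in s$. The covers $\cU_n$ will be constructed inductively, and will be locally finite. At the same time, each chain $s$ with $K_s\neq\emptyset$ will be given an open set $W_s\supseteq K_s$ and a simplex $y_s$ of $Y(W_s)$, such that
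\begin{equation}\label{eq:faces}
W_s\subseteq W_{d_js}\qquad\text{and}\qquad d_jy_s=y_{d_js}|_{W_s}.
\end{equation}
Restricting each $y_s$ to $U_s$ then gives the required map. Chains with $K_s=\emptyset$ need no data, because $Y(\emptyset)$ is a point.

Suppose that this has been done for $\cU_0,\dots,\cU_{n-1}$ and their chains, where $n\geq0$. For $x\in V$, the poset
$$
P_x=\{(m,j): m<n,\ x\in\overline{U_{m,j}}\}
$$
is finite. Each chain $s$ in $P_x$ has $x\in K_s\subseteq W_s$, so the germs of the $y_s$ define a map $B(P_x)\to Y_x$. Let $P_x^+$ be $P_x$ with a largest element $\infty$ adjoined. The map extends over $B(P_x^+)$, since $Y_x$ is a contractible Kan complex. As $B(P_x^+)$ is finite and the covers are locally finite, $x$ has an open neighbourhood $O_x$ with the following properties:
\begin{enumerate}
\item $O_x\subseteq W_s$ for each chain $s$ in $P_x$;
\item there is a map $h_x:B(P_x^+)\to Y(O_x)$ with $h_x(s)=y_s|_{O_x}$ for each chain $s$ in $P_x$;
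\item $O_x$ does not meet $\overline{U_{m,j}}$ if $m<n$ and $(m,j)\notin P_x$.
\end{enumerate}
By paracompactness and regularity, there is a locally finite open cover $\cU_n=\{U_{n,i}\}$ such that each $\overline{U_{n,i}}$ lies in some $O_{x(i)}$.

Each new chain has the form $s=t\cup\{(n,i)\}$, where $t$ is an old chain or is empty. If $K_s\neq\emptyset$, then $\overline{U_{m,j}}$ meets $O_{x(i)}$ for each $(m,j)\in t$. Hence $t\subseteq P_{x(i)}$ by property 3. Put
$$
W_s=O_{x(i)},\qquad y_s=h_{x(i)}(t\cup\{\infty\}).
$$
For the faces of $s$ which contain $(n,i)$, the conditions (\ref{eq:faces}) hold because $h_{x(i)}$ is a simplicial map. For the face $t$, they are properties 1 and 2.
\end{proof}

\begin{lemma}\label{lem:section}
Let $\bU$ be a finite or infinite sequence of open covers of a paracompact space $V$. Then $aN(\bU)(V)$ is nonempty if and only if $\bU$ has a disjoint refinement.
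\end{lemma}

\begin{proof}
Suppose that $\{V_{n,i}\}$ is a disjoint refinement, and let $S$ be the covering sieve that it generates. Define $N'\subseteq N(\bU)$ by
$$
N'(W)=B\{(n,i):W\subseteq V_{n,i}\}.
$$
If $W$ is nonempty, this poset has at most one element for each $n$, so it is totally ordered. Thus $N'\to S$ is a weak equivalence on sections over each nonempty $W$. A sheaf is the right Kan extension of its restriction to the nonempty open sets, so $aN'\simeq aS\simeq *$. The map $aN'\to aN(\bU)$ is the required section.

For the converse, write $p_{n,i}$ for the barycentric coordinates of a point $p\in|B(I)|$. Consider the space
$$
E=\{(x,p)\in V\times|B(I)| : x\in U_{n,i}\text{ whenever }p_{n,i}>0\}
$$
over $V$, and let $M$ be the presheaf of Lemma \ref{lem:sing}. A $k$-simplex of $N(\bU)(W)$ determines a map $W\times|\Delta^k|\to E$ over $V$. This defines a map $N(\bU)\to M$. If $aN(\bU)(V)$ is nonempty, then so is $aM(V)$, and Lemma \ref{lem:sing} gives a continuous section $x\mapsto(x,p(x))$ of $E\to V$.

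The sets $V_{n,i}=\{x:p_{n,i}(x)>0\}$ are open, they cover $V$, and $V_{n,i}\subseteq U_{n,i}$. For $i\neq j$, no simplex of $B(I)$ contains both $(n,i)$ and $(n,j)$. Hence $V_{n,i}\cap V_{n,j}=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V$ be a cozero set of $T$, and let $Y\to V$ be a local weak equivalence of sheaves. By Lemma \ref{lem:key}, there is a map $N(\bU)\to Y$ for some infinite sequence $\bU$ of open covers of $V$. Note that any point of $Y(V)$ is a section of $Y\to V$.

If $Y$ satisfies join descent, then $Y(V)\simeq\Map(N(\bU),Y)$ is nonempty. The sheaves which satisfy join descent are closed under limits and include the hypersheaves. By Lemma \ref{lem:reduce}, they are all hypersheaves. A presheaf of quasi-categories $X$ satisfies join descent if and only if $J\Hom(\Delta^n,X)$ does so for $n=0,1$. Statement 1 now follows from Lemma \ref{lem:quasi}.

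The same lemma shows that (a) and (b) are equivalent. Suppose that $T$ has property C. Then $V$ has property C by Lemma \ref{lem:cozero}, so $aN(\bU)(V)$ is nonempty by Lemma \ref{lem:section}. The map $N(\bU)\to Y$ factors through $aN(\bU)$, so $Y(V)$ is nonempty for every $Y$ as above. Lemma \ref{lem:reduce}, applied to the class of all sheaves, shows that $T$ is hypercomplete.

Finally, suppose that $T$ is hypercomplete, and let $\bU$ be an infinite sequence of open covers of $T$. The map $aN(\bU)\to *$ is a local weak equivalence of sheaves, and hence an equivalence. By Lemma \ref{lem:section}, $\bU$ has a disjoint refinement.
\end{proof}

\section{Postnikov Towers, Linear Coefficients, and Examples}\label{sec4}

Say that $T$ is \textbf{Postnikov complete} if its $\infty$-category of sheaves is the limit, along the truncation functors $\tau_{\leq k}$, of the $\infty$-categories of $k$-truncated sheaves. An open cover has \textbf{order} at most $r$ if each point lies in at most $r$ of its members. A paracompact space has covering dimension at most $n$ if and only if each open cover has an open refinement of order at most $n+1$.

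\begin{theorem}\label{thm:post}
Let $T$ be a paracompact space which is locally compact or first countable. Then $T$ is Postnikov complete if and only if each point has a closed neighbourhood of finite covering dimension.
\end{theorem}

\begin{proof}
Sufficiency is due to Lurie. Postnikov completeness is a local property, and it holds for paracompact spaces of finite covering dimension by \cite[Proposition 7.2.1.10 and Theorem 7.2.3.6]{HTT}.

Suppose that $T$ is Postnikov complete, and let $\cU_0,\cU_1,\dots$ be open covers of $T$. Let $Y_n$ be the sheafification of the join of $n+1$ copies of $\cU_n$. Then $\tau_{\leq k}Y_n\simeq *$ for $n>k$. Truncation preserves finite products, so the objects $\prod_{n\leq k}\tau_{\leq k}Y_n$ are the truncations of a single sheaf $Y$. This sheaf has nonempty stalks, and it maps to $Y_n\simeq\lim_k\tau_{\leq k}Y_n$ for every $n$. By Lemma \ref{lem:section}, there is a cover of $T$ by cozero sets $V$ with the following property:
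\begin{quote}
$(*)$ For every $n$, the trace of $\cU_n$ on $V$ has an open refinement of order at most $n+1$.
\end{quote}

Let $Z_0\supseteq Z_1\supseteq\cdots$ be a basis of closed neighbourhoods of a point $x$, and suppose that every $Z_n$ is infinite-dimensional. Choose $\cU_n$ so that its trace on $Z_n$ has no open refinement of order at most $n+1$. Some $V$ satisfying $(*)$ contains $x$, and hence contains some $Z_n$. This is a contradiction.

Now let $Z\subseteq T$ be compact and infinite-dimensional. Choose $\cU_n$ so that its trace on $Z$ has no open refinement of order at most $n(n+1)$. Finitely many sets satisfying $(*)$, say $r$ of them, cover $Z$. Then the trace of $\cU_r$ on $Z$ has an open refinement of order at most $r(r+1)$. This is again a contradiction.
\end{proof}

Some hypothesis beyond paracompactness is needed here, because all CW complexes are Postnikov complete (see \cite[Appendix A]{Haine}).

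Let $R$ be a commutative ring and $\mathbf{D}(R)$ its derived $\infty$-category. Every sheaf on $T$ with values in $\mathbf{D}(R)$ is a hypersheaf if and only if every such sheaf with zero stalks is zero. In that case these sheaves form the classical unbounded derived category of sheaves of $R$-modules. The classical bounded derived category always embeds fully faithfully among them \cite[Section 2.1.2]{SAG}.

\begin{theorem}\label{thm:linear}
Let $T$ be paracompact, and consider the following conditions.
\begin{enumerate}
\item Every sheaf on $T$ with values in $\mathbf{D}(R)$ is a hypersheaf.
\item For all flat sheaves of $R$-modules $A_0,A_1,\dots$ and all classes $c_n\in H^1(T,A_n)$, some product
$$
c_0c_1\cdots c_n\in H^{n+1}(T,A_0\otimes\cdots\otimes A_n)
$$
is zero.
\end{enumerate}
Then 2 implies 1, and the two are equivalent if $T$ is compact. In particular, 1 holds whenever $T$ has finite cohomological dimension for sheaves of $R$-modules.
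\end{theorem}

\begin{proof}
Assume 2. Let $F$ have zero stalks, and let $x:R\to F$ be a map from the constant sheaf. The sheaf of paths from $x$ to $0$ in $\Omega^\infty F$ has contractible stalks, so it receives a map from some $N(\bU)$ by Lemma \ref{lem:key}. Write $R[-]$ for the left adjoint of $\Omega^\infty$. Then $x$ factors through the cofibre of $R[N(\bU)]\to R$. Hence it factors through
$$
R\to Q_n=\operatorname{cofib}\big(R[N(\cU_0,\dots,\cU_n)]\to R\big)
$$
for every $n$.

The object $Q_n$ is the augmented chain complex of a finite join. So it is the tensor product of the two-term complexes $\bigoplus_iR[U_{m,i}]\to R$ for $m\leq n$. Each of these maps is surjective, and its kernel $A_m$ has free stalks. Let $c_m\in H^1(T,A_m)$ be the class of this extension. Then $Q_n\simeq(A_0\otimes\cdots\otimes A_n)[n+1]$, and the map $R\to Q_n$ is $\pm c_0\cdots c_n$. By 2, $x=0$. The same argument applies to the shifts of $F$, so $F(T)\simeq0$.

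If $i:Z\to T$ is a closed inclusion, then $i_*i^*F$ also has zero stalks, and so $(i^*F)(Z)\simeq0$. Let $V=\{f>0\}$ be a cozero set, and put $V_k=\{f>1/k\}$. The restriction $F(V_{k+1})\to F(V_k)$ factors through the sections of $F$ on the closed set $\{f\geq1/k\}$, so it is zero. Thus $F(V)\simeq\lim_kF(V_k)\simeq0$, which proves 1.

Conversely, assume 1, and let $T$ be compact. Given classes $c_n$ as in 2, multiplication by them defines a sequence
$$
R\to A_0[1]\to(A_0\otimes A_1)[2]\to\cdots.
$$
Its colimit has zero stalks, and so it is zero. Global sections on a compact Hausdorff space commute with filtered colimits \cite[Section 7.3.4]{HTT}. Hence the image of $1\in H^0(T,R)$ vanishes at a finite stage.
\end{proof}

Theorem \ref{thm:main} turns each result about property C into a result about descent. The following one comes from the sum theorem of \cite{AG}.

\begin{corollary}\label{cor:sum}
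A metrizable space which is a countable union of hypercomplete subspaces is hypercomplete. In particular, this holds for every metrizable space which is a countable union of finite-dimensional subspaces.
\end{corollary}

\begin{proof}
Let $T=\bigcup_kT_k$, where each $T_k$ has property C, and let $\bU$ be an infinite sequence of open covers of $T$. Partition $\mathbb{N}$ into infinite sets $N_k$. For each $k$, choose a disjoint refinement $\{V_{n,i}\}$ of the traces on $T_k$ of the covers $\cU_n$ with $n\in N_k$. The open sets
$$
\{x\in U_{n,i}: d(x,V_{n,i})<d(x,T_k-V_{n,i})\},\qquad n\in N_k,
$$
contain the $V_{n,i}$ and form a disjoint refinement of $\bU$. Here $d(x,\emptyset)=\infty$.
\end{proof}

\begin{example}
The following statements combine the theorems above with known constructions.
\begin{enumerate}
\item Spaces with property C are weakly infinite-dimensional \cite{AG}. So no strongly infinite-dimensional paracompact space is hypercomplete. The Hilbert cube is one such space.
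\item Pol's compactum \cite{Pol} has property C (see \cite[Chapter 6]{Eng}). It is therefore hypercomplete, although it is not a countable union of finite-dimensional subspaces. By Theorem \ref{thm:post}, it is not Postnikov complete.
\item Van Mill and Pol \cite{vMP} constructed a complete separable metric space with property C whose square is strongly infinite-dimensional. Hence the square of a hypercomplete Polish space need not be hypercomplete.
\item Dranishnikov \cite{Dran} constructed a compact metric space of infinite covering dimension and finite integral cohomological dimension. Such a space cannot have property C, by work of Ancel \cite{Ancel}. So it is not hypercomplete, although all sheaves on it with values in $\mathbf{D}(\ZZ)$ are hypersheaves.
\end{enumerate}
\end{example}

\begin{remark}
Both parts of Theorem \ref{thm:main} fail for general spaces, as a form of the example in \cite[Appendix A]{DHI} shows. Let $T$ have points $x_n,y_n$ for $n\geq0$. Let its nonempty open sets be $T_n=\{x_m,y_m:m\geq n\}$, $T_{n+1}\cup\{x_n\}$ and $T_{n+1}\cup\{y_n\}$. Each point has a smallest neighbourhood, and two of these cover $T$, so $T$ has property C. The join of an infinite sequence of covers of $V$ is sectionwise contractible over the smallest neighbourhood of any point of $V$, so every sheaf satisfies join descent. However, the equivalences $K(\ZZ,n)\simeq\Omega K(\ZZ,n+1)$ define a sheaf with value $K(\ZZ,n)$ on $T_n$ and contractible values on the other open sets. Its stalks are contractible, so it is not a hypersheaf.
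\end{remark}

\section{Galois Descent}\label{sec5}

Let $G$ be a profinite group. A presheaf $F$ on the finite $G$-sets is a sheaf if and only if it takes finite disjoint unions to products and
$$
F(G/H)\to F(G/N)^{h(H/N)}
$$
is an equivalence whenever $N$ is an open normal subgroup of an open subgroup $H$ \cite[Section 4.1]{CM}. Local weak equivalences are detected by the single stalk $\colim_NF(G/N)$. Sheaves over $G/H$ are the same as sheaves for the group $H$.

\begin{theorem}\label{thm:galois}
The site of finite $G$-sets is hypercomplete if and only if every Sylow subgroup of $G$ is finite.
\end{theorem}

\begin{lemma}\label{lem:finite}
Suppose that every Sylow subgroup of $G$ is finite. Then each sheaf $F$ with contractible stalk is equivalent to a point.
\end{lemma}

\begin{proof}
The following fact will be used three times. Let a finite group $\Gamma$ act on a pointed space $Y$, and let $m\geq2$. If $\pi_tY$ is uniquely $|\Gamma|$-divisible for all $t\geq m$, then
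\begin{equation}\label{eq:fixed}
\pi_t(Y^{h\Gamma})\cong(\pi_tY)^\Gamma\qquad\text{for } t\geq m.
\end{equation}
To see this, replace $Y$ by its $(m-1)$-connected cover, which changes neither side. Then use the Postnikov tower and the vanishing of $H^s(\Gamma,\pi_tY)$ for $s>0$.

Suppose first that $F$ is pointed by a global section. For a prime $q$, let $F_q$ be the fibre of the $q$-th power map of $\Omega F$. It is a pointed sheaf with contractible stalk, and there are exact sequences
\begin{equation}\label{eq:moore}
\pi_{t+2}F(S)\xrightarrow{q}\pi_{t+2}F(S)\to\pi_tF_q(S)\to\pi_{t+1}F(S)\xrightarrow{q}\pi_{t+1}F(S).
\end{equation}
So $\pi_tF_q(S)$ is killed by $q^2$ for $t\geq2$.

A Sylow $q$-subgroup of $G$ is finite, so some open normal subgroup $G'$ meets it trivially. The order of $G'$ is then prime to $q$. If $N'\subseteq N\subseteq G'$ are open normal subgroups of $G$, then $\pi_tF_q(G/N)\to\pi_tF_q(G/N')$ is injective for $t\geq2$, by (\ref{eq:fixed}). The colimit over $N'$ is zero, so $\pi_tF_q(G/N)=0$ for $t\geq2$. By (\ref{eq:fixed}) again, the same is true for every open normal subgroup $N$ of $G$.

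This holds for all $q$. By (\ref{eq:moore}), $\pi_tF(G/N)$ is therefore a rational vector space for $t\geq4$. A third application of (\ref{eq:fixed}) shows that $\pi_tF(G/G)$ injects into $\pi_t$ of the stalk for $t\geq4$, and so it is zero.

For general $F$, apply this argument to each open subgroup $H$ and each base point in $F(G/H)$. It follows that all sections of $F$ are $3$-truncated. So $F$ is a hypersheaf, and $F\to *$ is an equivalence.
\end{proof}

\begin{lemma}\label{lem:infinite}
Let $A$ be an infinite abelian pro-$p$ group. There is a sheaf $F$ on the finite $A$-sets with the following properties.
\begin{enumerate}
\item The space $F(*)$ is not connected.
\item For each embedding of $A$ as a closed subgroup of a profinite group $G$, the sheaf $F_G(S)=F(S|_A)$ on the finite $G$-sets has contractible stalk.
\end{enumerate}
\end{lemma}

\begin{proof}
For an open subgroup $N\subseteq A$ and a finite $A$-set $S$, let $\cO_N(S)$ be the spectrum of maps from the homotopy quotient $(S/N)_{h(A/N)}$ to the complex $K$-theory spectrum $KU$. Put $\cO=\colim_N\cO_N$. This is a presheaf of commutative $KU$-algebras. It takes finite disjoint unions to products, and its stalk is $KU$.

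For a finite $p$-group $\Gamma$, Atiyah's completion theorem \cite{Atiyah} shows that the $K$-theory of the classifying space vanishes in odd degrees, and that its reduction mod $p$ in degree zero is the representation ring mod $p$. Hence
$$
\pi_0(\cO/p)(*)=\mathbb{F}_p[\widehat A],
$$
where $\widehat A$ is the group of continuous characters of $A$.

The group $\widehat A$ is an infinite abelian $p$-group, so it has a strictly increasing sequence of finite subgroups $1=C_0\subset C_1\subset\cdots$. Let $e_m\in\ZZ[\widehat A]$ be the sum of a set of coset representatives for $C_{m-1}$ in $C_m$. Regard $e_m$ as an element of $\pi_0\cO(*)$, and define
$$
E=\colim\big(\cO\xrightarrow{e_1}\cO\xrightarrow{e_2}\cO\to\cdots\big)/p.
$$
The product $e_1\cdots e_m$ is the sum of the elements of $C_m$, which is nonzero in $\mathbb{F}_p[\widehat A]$. Thus $\pi_0E(*)\neq0$. On the other hand, $e_m$ acts on the stalk of $\cO$ as the integer $[C_m:C_{m-1}]$, which is divisible by $p$. Thus the stalk of $E$ is zero.

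Next, $E$ is a sheaf. If $N\subseteq H'\subseteq H$ are open subgroups, then $\cO_N(A/H)\simeq\cO_N(A/H')^{h(H/H')}$. For a finite group $\Gamma$, the Tate spectrum $KU^{t\Gamma}$ is rational \cite{GM}. So $(M/p)^{t\Gamma}\simeq0$ for every $KU$-module $M$ with $\Gamma$-action, and therefore the functor $M\mapsto(M/p)^{h\Gamma}\simeq(M/p)_{h\Gamma}$ preserves colimits. The sheaf condition thus passes through both of the filtered colimits which define $E$.

Put $F=\Omega^\infty E$. Statement 1 has been proved. For statement 2, let $N$ be an open normal subgroup of $G$. The $A$-set $G/N$ is a finite union of copies of $A/(A\cap N)$. So a homotopy class in $E((G/N)|_A)$ is a finite list of classes in $E(A/(A\cap N))$. Since the stalk of $E$ is zero, they all vanish on $A/H$ for some open $H\subseteq A\cap N$. Choose an open normal subgroup $N'\subseteq N$ of $G$ with $A\cap N'\subseteq H$. Any $A$-map $A/(A\cap N')\to A/(A\cap N)$ is a translation followed by the projection, so the given class vanishes on $G/N'$. Hence the stalk of $F_G$ is contractible.
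\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
If the Sylow subgroups of $G$ are finite, then so are those of its open subgroups. By Lemma \ref{lem:finite}, every local weak equivalence of sheaves $Y\to G/H$ is an equivalence. The site is then hypercomplete by Lemma \ref{lem:reduce}.

Suppose that $G$ has an infinite Sylow $p$-subgroup. By a theorem of Zelmanov \cite{Zel}, every infinite compact group contains an infinite abelian subgroup. So $G$ contains a closed infinite abelian pro-$p$ group $A$. For the sheaf $F_G$ of Lemma \ref{lem:infinite}, the map $F_G\to *$ is a local weak equivalence but not an equivalence.
\end{proof}

\begin{corollary}
The \'etale site of a Noetherian scheme $X$ is hypercomplete if and only if $\dim X\leq0$ and every residue field of $X$ is separably closed or real closed.
\end{corollary}

\begin{proof}
If $\dim X\leq0$, the question reduces to the finitely many residue fields. By the Artin--Schreier theorem, a finite subgroup of an absolute Galois group has order at most $2$. So all Sylow subgroups are finite if and only if the whole group has order at most $2$, that is, the field is separably closed or real closed. Now apply Theorem \ref{thm:galois}.

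Suppose that $\dim X>0$. Then $X$ has a locally closed subscheme $\Spec\Lambda$, where $\Lambda$ is a Noetherian domain which is not a field. Let $K$ be its fraction field. By the Krull--Akizuki theorem, there are a discrete valuation $v$ of $K$ and a nonzero $t\in\Lambda$ with $v(t)>0$. Choose a prime $p$ different from the characteristic of $K$, and put $U=\Spec\Lambda[1/pt]$.

The compatible systems of primitive $p^m$-th roots of unity and $p^m$-th roots of $t$ form a torsor over $U$ under $G=\ZZ_p\rtimes\ZZ_p^\times$. The associated homomorphism $\Gal(K^{\mathrm{sep}}/K)\to G$ has infinite image, since the extensions $K(t^{1/p^m})$ have unbounded ramification at $v$. The group $G$ has an open torsion-free pro-$p$ subgroup, so the image contains a copy of $\ZZ_p$. Lift a topological generator, and take the $p$-part of the closed subgroup that the lift generates. This gives a closed subgroup $A\cong\ZZ_p$ of $\Gal(K^{\mathrm{sep}}/K)$ which embeds in $G$.

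The torsor defines a geometric morphism $g$ from \'etale sheaves on $U$ to sheaves for $G$. The generic point defines a geometric morphism $f$ from sheaves for $A$ to \'etale sheaves on $U$. For the sheaf $F$ of Lemma \ref{lem:infinite}, one has $g_*f_*F=F_G$. The sheaf $Y=g^*F_G$ has contractible stalks. The identity of $F(*)$ factors as $F_G(*)\to Y(U)\to F(*)$, so $Y(U)$ is not connected.

Finally, choose a closed immersion $i$ of $U$ into an open subscheme $X'$ of $X$. The sheaf $i_*Y$ has contractible stalks, and its space of global sections is $Y(U)$. Regarded as a sheaf over $X'$, it gives a local weak equivalence of \'etale sheaves on $X$ which is not an equivalence.
\end{proof}

\end{document}
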